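\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{step}{Step}
\newtheorem{cas}{Case}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\title[Rational curves through points of elliptic K3 surfaces]
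{Rational curves through points of elliptic K3 surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J28, 14J27, 14G15, 11G05.}
\keywords{K3 surfaces, rational curves, elliptic fibrations, finite fields.}

\begin{document}

\begin{abstract}
We show that every closed point of an elliptic K3 surface over $\overline{\bF}_p$, $p\geq 5$, lies on a rational curve. More precisely, finitely many points on smooth fibres always lie on a single irreducible rational curve. This answers Bogomolov's question for all K3 surfaces of Picard rank at least five, including all supersingular ones, and gives the same conclusion for Enriques surfaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A K3 surface which is not uniruled contains only countably many rational curves. Over an uncountable field these curves miss almost every point, but over a countable field there is no such obstruction. This led Bogomolov to the following question (see \cite{BT05, BHT11}), which we state for finite fields.

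\begin{question}[Bogomolov]\label{q-bog}
Let $X$ be a K3 surface over $\overline{\bF}_p$. Does every closed point of $X$ lie on a rational curve?
\end{question}

Bogomolov and Tschinkel gave a positive answer for Kummer surfaces \cite{BT05}, using the group law and the Frobenius endomorphism of the covering abelian surface. The answer is also positive for uniruled surfaces. We know of no other earlier cases, apart from those that reduce to these two, although we cannot exclude overlap with very recent work. Much more is known on the weaker problem of finding infinitely many rational curves \cite{BT00, BHT11, LL12, Tay20, CGL22}.

We answer Question \ref{q-bog} for every elliptic K3 surface in characteristic $p\geq 5$. The fibration may be isotrivial, it need not have a section, and there is no condition on the Picard rank or on the height.

\begin{theorem}[see Section \ref{s-proof}]\label{t-main}
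Let $X\to\bP^1$ be an elliptic K3 surface over $\overline{\bF}_p$, where $p\geq 5$. Let $x_1,\dots,x_r$ be closed points of $X$ lying on smooth fibres. Then there is an irreducible rational curve on $X$ containing $x_1,\dots,x_r$.

In particular, every closed point of $X$ lies on a rational curve.
\end{theorem}

Thus these surfaces behave on closed points like rationally connected varieties, even when they are ordinary and so carry no moving rational curve.

\begin{corollary}[see Corollary \ref{c-rank5}]\label{c-intro}
Let $X$ be either a K3 surface of Picard rank at least $5$ or an Enriques surface over $\overline{\bF}_p$, where $p\geq5$. Then every closed point of $X$ lies on a rational curve. Moreover, $X$ has a dense open subset in which any finitely many closed points lie on an irreducible rational curve.
\end{corollary}

For supersingular K3 surfaces this is predicted by Artin's unirationality conjecture \cite{Art74}, and we obtain it for every Artin invariant. We do not prove Artin's conjecture itself, as we have no bound on the degrees of our curves. We also leave Question \ref{q-bog} open for $p\leq3$, and for K3 surfaces without an elliptic fibration, which have Picard rank at most $4$.

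The proof has three parts. First we dominate $X$ by a K3 surface with two elliptic fibrations $f$ and $g$ which contract no common curve. Each fibration has fibrewise multiplication maps, and these send rational curves to rational curves. Next we count points over a large finite field. Multiplying one rational curve along $f$ reaches a positive proportion of all points, and a given point $x$ can be reached from a positive proportion of all points by multiplying along $g$ and then along $f$. Finally, these two sets meet because K3 surfaces are simply connected.

Several ingredients come from earlier work. Multiplication maps and Tate--Shafarevich twists were used to construct rational multisections by Bogomolov--Tschinkel \cite{BT00} and, in positive characteristic, by Tayou \cite{Tay20}. Section \ref{s-count} adapts the method of Gupta--Murty \cite{GM84, GM86} for primitive roots and primitive points, which Hall--Voloch \cite{HV06} developed over function fields. The idea of playing two fibrations against simple connectedness appears in work of Corvaja--Zannier and Demeio on the Hilbert property \cite{CZ17, Dem21}, and that of alternating between fibrations over a finite field in work of Bourgain--Gamburd--Sarnak \cite{BGS16}.

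\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item We work over $k=\overline{\bF}_p$ with $p\geq5$. The letter $\ell$ denotes a prime.
\item We put $K=k(\bP^1)$ and fix an algebraic closure $\Kbar$. For a finite extension $L\subset\Kbar$ of $K$ we write $G_L=\Aut(\Kbar/L)$.
\item A \emph{rational curve} is an integral curve with normalisation $\bP^1$.
\item An \emph{elliptic fibration} on a K3 surface $X$ is a morphism $h\colon X\to\bP^1$ whose generic fibre $X_\eta$ is a smooth geometrically connected curve of genus one. An integral curve is \emph{vertical} if it is contracted by $h$, and a \emph{multisection} otherwise. The \emph{degree} of a multisection is its degree over $\bP^1$.
\item We write $J_h\to\bP^1$, or just $J$, for the Jacobian fibration, and $[X]$ for the class of $X_\eta$ in $H^1(K,J_\eta)$.
\item For a positive integer $n$ we put $\vartheta(n)=\sum_{\ell\mid n}1/\ell$.
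\end{enumerate}

\subsection{Elliptic K3 surfaces}

The following facts can be found in \cite[Chapters 1, 2, 11 and 13]{Huy16}.

\begin{enumerate}
\item[(K1)] A K3 surface is simply connected. Every ample class is represented by a sum of rational curves, so every elliptic fibration has a rational multisection.
\item[(K2)] A non-zero nef class of square zero is a multiple of the fibre class of an elliptic fibration. A class in the closed positive cone is nef if it is non-negative on all $(-2)$-curves.
\item[(K3)] The fibre class of an elliptic fibration is primitive. The components of the singular fibres are rational, and the Euler numbers of these fibres add up to $24$.
\item[(K4)] The Jacobian $J$ is a K3 surface with the same Picard rank and the same types of fibres as $X$. The Tate--Shafarevich group of $J$ is isomorphic to $\Br(J)$, and its elements are the classes of the elliptic K3 surfaces with Jacobian $J$.
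\end{enumerate}

Let $T$ and $X$ be elliptic K3 surfaces with Jacobian $J$. We say that $T$ \emph{lies over} $X$ if $[X]=n[T]$ for some $n\geq1$. In this case there is a morphism
\[
m\colon T_\eta\to\Pic^n(T_\eta)\simeq X_\eta,\qquad m(z+u)=m(z)+nu\quad(u\in J_\eta).
\]
It extends to a finite surjective morphism over the open subset of $\bP^1$ where the fibres are smooth.

\begin{lemma}\label{l-twist}
Let $X$ be an elliptic K3 surface with $\rho(X)<22$. For every large prime $\ell$ there is an elliptic K3 surface $T$ lying over $X$ on which every divisor has fibre degree divisible by $\ell$.
\end{lemma}

\begin{proof}
Suppose $\ell\neq p$ does not divide the order of $[X]$. Then $[X]=\ell\alpha$ for a multiple $\alpha$ of $[X]$. As $\rho(J)<b_2(J)$, the Kummer sequence gives $\beta\in\Br(J)$ of order $\ell$. Take $[T]=\alpha+\beta$. If $T$ has a divisor of fibre degree $n$, then $n[T]=0$, and so $\ell\mid n$.
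\end{proof}

When $\rho(X)=22$ we use automorphisms instead.

\begin{lemma}\label{l-salem}
Let $X$ be a K3 surface with $\rho(X)=22$. There is $\varphi\in\Aut(X)$ such that $(\varphi^{n})^*F\cdot C\to+\infty$ for every non-zero nef divisor class $F$ and every integral curve $C$.
\end{lemma}

\begin{proof}
By \cite{Yu18, Bra18}, every such surface in odd characteristic has an automorphism $\varphi$ whose characteristic polynomial on $\NS(X)$ is a Salem polynomial of degree $22$. This means that it is irreducible over $\bQ$, with roots $\lambda>1$, $\lambda^{-1}$ and twenty roots of modulus one. By irreducibility, a non-zero rational class has a non-zero component on each eigenline. Hence $(\varphi^{n})^*F\cdot C=c\lambda^n+O(1)$ with $c\neq0$. Since $F$ is nef, $c>0$.
\end{proof}

\subsection{Multiplication maps}\label{ss-mult}

Let $h\colon X\to\bP^1$ be an elliptic fibration, and let $X^h\subset X$ be the union of its smooth fibres. We fix a divisor $A$ of fibre degree $d_h>0$. For $w\in X^h$ on the fibre $X_t$, we set
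\[
\pi_h(w)=[d_hw-A|_{X_t}]\in J_t.
\]
This defines a morphism $X^h\to J$ such that $\pi_h(w+u)=\pi_h(w)+d_hu$.

We also fix a ring $R_h$ of endomorphisms of $J_\eta$. If $h$ is not isotrivial, then $R_h=\bZ$. Otherwise $J_\eta$ is a twist of an elliptic curve $E_0/k$ by a cocycle with values in the cyclic group $\Aut(E_0)$. We then take for $R_h$ an imaginary quadratic order in $\End(E_0)$ containing $\Aut(E_0)$, which exists because $k=\overline{\bF}_p$. It commutes with the cocycle, so it acts on $J_\eta$ and on the smooth fibres of $J$.

\begin{lemma}\label{l-move}
Let $w_1,\dots,w_r\in X^h(k)$ lie on a rational curve, and let $v_j\in R_h\pi_h(w_j)$. Suppose that there are pairwise coprime positive integers $M,n_1,\dots,n_r$ such that
\[
Mn_j\pi_h(w_j)=0\quad\text{and}\quad n_jv_j=0\qquad(1\leq j\leq r).
\]
Then $w_1+v_1,\dots,w_r+v_r$ lie on a rational curve.
\end{lemma}

\begin{proof}
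Write $v_j=a_j\pi_h(w_j)$ and $\pi_h(w_j)=\alpha_j+\beta_j$, where $M\alpha_j=0$ and $n_j\beta_j=0$. Since $n_jv_j=0$, we have $a_j\alpha_j=0$. Choose $a\in R_h$ with $a\equiv0\bmod M$ and $a\equiv a_j\bmod n_j$ for all $j$. The morphism
\[
X^h\to X^h,\qquad w\mapsto w+a\pi_h(w)
\]
sends $w_j$ to $w_j+v_j$. The given rational curve meets a smooth fibre, so it is a multisection. Its image is again a rational multisection.
\end{proof}

\subsection{Monodromy}

Let $L/K$ be a finite extension and let $E/L$ be an elliptic curve with non-constant $j$-invariant. We use the following results.

\begin{enumerate}
\item[(M1)] (Lang--N\'eron \cite{LN59}) The group $E(L)$ is finitely generated.
\item[(M2)] (Igusa \cite{Igu59, Igu68}) The image of $G_L$ in $\Aut(E(\Kbar)[\ell^\infty])$ is an open subgroup of $\SL_2(\bZ_\ell)$ if $\ell\neq p$, and of $\bZ_p^\times$ if $\ell=p$. For large $\ell$, its image in $\Aut(E[\ell])$ is $\SL_2(\bF_\ell)$.
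\item[(M3)] For odd $\ell\neq p$, each inertia group acts on $E[\ell]$ through a group of order dividing $12\ell$. At a pole of $j$ this order is divisible by $\ell$ for large $\ell$, by Tate's uniformisation (see \cite[Chapters IV and V]{Sil94}).
\end{enumerate}

By (M3), the covers defined by $E[\ell]$-torsors are tamely ramified for odd $\ell\neq p$.

\begin{lemma}\label{l-affine}
For every large $\ell$, depending only on $E/L$, and every $E[\ell]$-torsor $\mathcal{P}$ over $L$, the following hold.
\begin{enumerate}
\item Either $G_L$ acts on $\mathcal{P}$ as $\bF_\ell^2\rtimes\SL_2(\bF_\ell)$, or it fixes one point and is transitive on the others.
\item If a point of $\mathcal{P}$ is not fixed by $G_L$, then its field of definition has positive genus.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The image $\Gamma$ of $G_L$ in the affine group surjects onto $\SL_2(\bF_\ell)$, so it contains either all translations or no non-trivial one. In the second case $\Gamma\simeq\SL_2(\bF_\ell)$, and $\Gamma$ fixes the unique fixed point of its central involution.

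(2) Suppose not. Then $L$ has genus zero. By (1), $\mathcal{P}$ defines a cover of $\bP^1$ of degree $\ell^2$ all of whose components are rational. Let $I_v\subset\Gamma$ be an inertia group at a place $v$ of $L$, and let $c_v$ be the number of its orbits on $\mathcal{P}$. The Hurwitz formula gives
\[
\sum_v(\ell^2-c_v)\leq2\ell^2.
\]
A non-trivial affine map fixes at most $\ell$ points, so $c_v\leq\ell^2/|I_v|+\ell$.

The $\PSL_2(\bF_\ell)$-cover defined by $E[\ell]$ is tame and not cyclic, so it has at least three branch points. At each of them $|I_v|\geq3$, since $-1$ is the only involution in $\SL_2(\bF_\ell)$. One of them is a pole of $j$, where $|I_v|\geq\ell$. Hence the sum is at least $7\ell^2/3-4\ell$. This is a contradiction for $\ell>12$.
\end{proof}

\section{K3 surfaces with two fibrations}

\subsection{Transverse fibrations}

\begin{definition}
Two elliptic fibrations on a K3 surface are \emph{transverse} if no curve is vertical for both.
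\end{definition}

For Picard rank two, the congruence in the next lemma goes back to van Geemen \cite{vG05}.

\begin{lemma}\label{l-second}
Let $f\colon T\to\bP^1$ be an elliptic K3 surface with fibre class $F$, and let $F\cdot\NS(T)=D\bZ$ with $D>0$. Suppose that $H\in\NS(T)$ satisfies
\begin{enumerate}
\item $H\cdot F=D$;
\item $H\cdot\Theta>0$ for every vertical curve $\Theta$;
\item $H^2=2s$ with $s\not\equiv-1\bmod D$.
\end{enumerate}
Then $T$ has an elliptic fibration transverse to $f$.
\end{lemma}

\begin{proof}
Put $G=DH-sF$. Then $G^2=0$, $G\cdot F=D^2$, and $G$ is positive on all $f$-vertical curves. By (K2) it suffices to show that $G$ is nef.

Otherwise there is a $(-2)$-curve $\Theta$ with $G\cdot\Theta<0$. It is a multisection, so $F\cdot\Theta=iD$ and $G\cdot\Theta=-jD$ for integers $i,j\geq1$. We can write
\[
\Theta=\frac{iG-jF}{D}+\Theta',\qquad\Theta'\cdot F=\Theta'\cdot G=0,
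\]
and then $-2=-2ij+\Theta'^2$. The Hodge index theorem forces $i=j=1$ and $\Theta'=0$. Thus $\Theta=H-\frac{s+1}{D}F$. As $F$ is primitive, this contradicts (3).
\end{proof}

\begin{proposition}\label{p-two}
Let $X\to\bP^1$ be an elliptic K3 surface. There is an elliptic K3 surface $f\colon Y\to\bP^1$ lying over $X$ which has an elliptic fibration $g$ transverse to $f$.
\end{proposition}

\begin{proof}
Suppose that $\rho(X)=22$. We take $Y=X$ and $g=f\circ\varphi^n$, with $\varphi$ as in Lemma \ref{l-salem}. The $f$-vertical curves have finitely many classes, so $g$ is transverse to $f$ for large $n$.

Suppose now that $\rho(X)<22$. Let $T$ be given by Lemma \ref{l-twist} for a prime $\ell>1008$, and define $F$ and $D$ as in Lemma \ref{l-second}. Then $\ell\mid D$. Choose $H_0\in\NS(T)$ with $H_0\cdot F=D$.

\begin{cas}
Suppose that $T$ has a reducible fibre.
\end{cas}

A fibre has at most $21$ components, of multiplicities at most $6$, so the sum $\mu$ of these multiplicities is at most $126$. The kernel of the intersection form on the components of a fibre is spanned by the fibre. Hence there is a vertical $\bQ$-divisor $V$ such that, in each fibre, $H_0+V$ has degree $D/\mu$ on every component. A component of a reducible fibre has square $-2$, and its intersection numbers with the other components add up to at most $4$. So $H_1=H_0+\lfloor V\rfloor$ has degree at least $D/126-4>4$ on every vertical curve.

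Let $\Theta$ be a component of a reducible fibre. For $i=0,1,2$, the class $H_1+i\Theta$ satisfies (1) and (2) of Lemma \ref{l-second}. The three integers $\frac12(H_1+i\Theta)^2$ have second difference $-2$, so they are not all congruent modulo $D$. One of the three classes therefore satisfies (3), and we take $Y=T$.

\begin{cas}
Suppose that all fibres of $T$ are irreducible.
\end{cas}

Now (2) follows from (1). Write $H_0^2=2s$. If $s\not\equiv-1\bmod D$, we take $Y=T$. Otherwise, choose a positive integer $u$ prime to $D$ with $u\equiv2\bmod\ell$, and let $Y$ be the elliptic K3 surface with $[Y]=u[T]$. Its fibres are irreducible. Since $D[T]=0$, it lies over $T$, and hence over $X$.

We use the standard description of $Y$ as the fine moduli space of sheaves on $T$ with Mukai vector $v=(0,F,u)$; see \cite{Bri98}, \cite[Chapters 11 and 16]{Huy16} and, for positive characteristic, \cite{LO15}. Give $\bZ\oplus\NS(T)\oplus\bZ$ the pairing
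\[
\langle(a,c,b),(a',c',b')\rangle=c\cdot c'-ab'-a'b.
\]
The universal sheaf induces an isometry $\NS(Y)\simeq v^\perp/\bZ v$, which sends the fibre class of $Y$ to $\pm(0,0,1)$.

If $(a,c,b)\in v^\perp$, then $au=c\cdot F$, and so $D\mid a$. Thus all fibre degrees on $Y$ are divisible by $D$. Up to sign, the vector $(D,uH_0,0)\in v^\perp$ gives a class of fibre degree $D$ and square $2u^2s$. As $u^2s\equiv-4\not\equiv-1\bmod\ell$, Lemma \ref{l-second} applies to $Y$.
\end{proof}

For the rest of this section $Y$ is a K3 surface with transverse elliptic fibrations $f$ and $g$.

\subsection{Independence of covers}

Let $h\in\{f,g\}$. An \emph{$h$-cover} is a finite surjective morphism $W\to h^{-1}(U)$ whose fibres over closed points all have the same number of points, where $U\subset\bP^1$ is dense open and $W$ is smooth and connected.

We need one example. Let $B$ be a smooth connected curve and let $z\colon B\to Y$ be a morphism with $h\circ z$ non-constant. Shrink $B$ and $U$ so that $B\to U$ is finite with fibres of constant cardinality, and so that the fibres of $h$ over $U$ are smooth and of constant $p$-rank. Then for every $M\geq1$ the morphism
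\begin{equation}\label{e-cover}
W_h(z,M):=B\times_{\bP^1}J_h\to Y,\qquad(b,u)\mapsto z(b)+Mu
\end{equation}
is an $h$-cover.

\begin{lemma}\label{l-indep}
If $W$ is an $f$-cover and $W'$ is a $g$-cover, then $W\times_YW'$ is irreducible.
\end{lemma}

\begin{proof}
Let $L$ be the separable closure of $k(Y)$ in $k(W)$, and let $W_s$ be the normalisation of $f^{-1}(U)$ in $L$. The morphism $W\to W_s$ is bijective. So every closed fibre of $W_s\to f^{-1}(U)$ has $[L:k(Y)]$ points, and this morphism is \'etale. Therefore the Galois closure $\widetilde{L}$ of $L/k(Y)$ is ramified only along $f$-vertical curves. In the same way $W'$ gives fields $L'\subset\widetilde{L}'$ ramified only along $g$-vertical curves.

By transversality, $\widetilde{L}\cap\widetilde{L}'$ is unramified along every curve of $Y$. By purity and (K1) it equals $k(Y)$. Hence $L\otimes_{k(Y)}L'$ is a field, and $k(W)\otimes_{k(Y)}k(W')$ has a single prime ideal. Since $W\times_YW'$ is finite and flat over an open subset of $Y$, it is irreducible.
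\end{proof}

\begin{corollary}\label{c-count}
Let $W=W_f(z,M)$, with $z\colon B\to Y$, and let $W'$ be a $g$-cover, all defined over $\bF_q$. Let $Z_b$ be the fibre of $W\times_YW'\to B$ over $b$. There are a finite set $\Sigma\subset B(k)$ and a constant $c$ such that
\[
|\#Z_b(\bF_Q)-Q|\leq c\sqrt{Q}
\]
for every power $Q$ of $q$ and every $b\in B(\bF_Q)\setminus\Sigma$.
\end{corollary}

\begin{proof}
If $B'\to B$ is a finite cover by a smooth connected curve over $k$, then after shrinking $W\times_BB'$ is again of the form \eqref{e-cover}. By Lemma \ref{l-indep}, the generic fibre of $W\times_YW'\to B$ is therefore a geometrically irreducible curve. The same holds for all but finitely many fibres. We conclude by the Lang--Weil estimate \cite{LW54}, which is uniform in families.
\end{proof}

\subsection{Rational multisections}

Here $Y_\eta$, $J_\eta$, $\pi$ and $d$ refer to $f$. The multisections of $f$ correspond to the $G_K$-orbits in $Y_\eta(\Kbar)$. Let
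\[
\mathcal{V}\subset J_\eta(\Kbar)\otimes\bQ
\]
be the span of the elements $\pi(z)\otimes1$, where $z\in Y_\eta(\Kbar)$ lies on a rational multisection.

\begin{proposition}\label{p-isotrivial}
If $f$ is isotrivial, then $\mathcal{V}\neq0$.
\end{proposition}

\begin{proof}
The Euler number of a singular fibre is at most twice the number of its components. By (K3), there are at least twelve $g$-vertical rational curves, and these are multisections of $f$. It is thus enough to show that the set
\[
\cT=\{z\in Y_\eta(\Kbar)\mid\pi(z)\text{ is torsion}\}
\]
accounts for at most four rational multisections.

Let $J_\eta$ be a twist of $E_0/k$. Then $\cT$ is a torsor under $E_0(k)$. After choosing an origin, $G_K$ acts on $\cT$ through a group $\Gamma$ of automorphisms of the curve $E_0$. This group is finite, as it preserves the non-empty finite set $\pi^{-1}(0)$.

Let $\widetilde{B}\to\bP^1$ be the corresponding $\Gamma$-cover. The curve $J_\eta$ becomes constant over $k(\widetilde{B})$, so $\widetilde{B}\times E_0$ separably dominates $J$. As $J$ has a non-zero regular $2$-form, $\widetilde{B}$ is not rational. If $z\in\cT$ has trivial stabiliser in $\Gamma$, then its multisection dominates $\widetilde{B}$ and is not rational either. The remaining orbits correspond to the branch points of $E_0\to E_0/\Gamma$. By the Hurwitz formula there are at most four of them.
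\end{proof}

\begin{proposition}\label{p-rank}
If $f$ is not isotrivial, then $\mathcal{V}$ has infinite dimension.
\end{proposition}

\begin{proof}
Suppose that $\dim\mathcal{V}<\infty$.

\setcounter{step}{0}
\begin{step}
There is a constant $c$ such that, for every $T$ lying over $Y$, the degree of a rational multisection of $T$ has no prime factor larger than $c$.
\end{step}

The group $G_K$ acts on $\mathcal{V}$ through a finite quotient. So the stabilisers of the elements of $\mathcal{V}$ are the groups $G_L$ for finitely many separable extensions $L/K$. Choose $\ell_0\geq p$ such that Lemma \ref{l-affine} holds for $J_\eta$ over all these fields whenever $\ell>\ell_0$.

Let $z\in T_\eta(\Kbar)$ lie on a rational multisection. Let $m\colon T_\eta\to Y_\eta$ be the map given by $[Y]=n[T]$. Then $P=\pi(m(z))$ defines an element of $\mathcal{V}$, with stabiliser $G_L$ say. For $\sigma\in G_L$ the point $dn(\sigma z-z)=\sigma P-P$ is torsion. Thus $G_L$ preserves the set $z+J_\eta(\Kbar)_{\mathrm{tors}}$. Note that $G_L$ contains the stabiliser of $z$.

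Let $\ell>\ell_0$, and let $\cT_a$ be the quotient of this set by the prime-to-$\ell$ torsion and by $J_\eta[\ell^a]$. The image $z_a\in\cT_a$ of $z$ is fixed by $G_L$ for large $a$. Suppose that $z_{a+1}$ is fixed but $z_a$ is not. The fibre of $\cT_a\to\cT_{a+1}$ through $z_a$ is then a $J_\eta[\ell]$-torsor over $L$. The field of definition of $z_a$ is contained in $K(z)$, so it has genus zero. This contradicts Lemma \ref{l-affine}(2). Hence $z_0$ is fixed.

It follows that the $G_L$-orbit of $z$ lies in $z+J_\eta(\Kbar)[M]$, for some $M$ with no prime factor larger than $\ell_0$. The order of the affine group of this set has no prime factor larger than $\ell_0+1$. The degree $[K(z):K]$ is the product of $[L:K]$, the size of the orbit and a power of $p$. This proves the claim.

\begin{step}
We reach a contradiction.
\end{step}

If $\rho(Y)<22$, then Step 1 contradicts Lemma \ref{l-twist} and (K1).

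If $\rho(Y)=22$, let $C$ be a rational multisection and let $F$ be the fibre class. With $\varphi$ as in Lemma \ref{l-salem}, the numbers $a_n=F\cdot\varphi^n(C)$ tend to infinity. Let $\Pi$ be the product of the primes up to $c$. If $n$ is a multiple of the order of $\varphi$ on $\NS(Y)/a_0\Pi\NS(Y)$, then $a_n=a_0e_n$ with $e_n\equiv1\bmod\Pi$. For large such $n$, the integer $e_n$ has a prime factor larger than $c$. This contradicts Step 1 for $T=Y$.
\end{proof}

\section{Generators of groups of points}\label{s-count}

In this section $B$ is a smooth geometrically connected curve over $\bF_q$, and $\cE\to B$ is an elliptic curve over $B$. If $\cE$ is not isotrivial, we put $R=\bZ$. If $\cE$ is isotrivial, we suppose that an imaginary quadratic order $R$ acts on it, and we fix an elliptic curve $E_0/\bF_q$ with the same $j$-invariant. We take $q$ so large that all automorphisms of $E_0$ are defined over $\bF_q$.

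From now on $Q=q^N$, where \emph{$N$ is a prime}. The symbol $o(\cdot)$ refers to $N\to\infty$, all other data being fixed. For $b\in B(\bF_Q)$ we put $A_b=\cE_b(\bF_Q)$. We have $\#A_b=Q+O(\sqrt{Q})$ and $\#A_b\leq4Q$.

\subsection{The structure of the groups}

\begin{lemma}\label{l-constant}
Let $E/\bF_q$ be an elliptic curve and let $M$ be a multiple of $\#E(\bF_q)$. Then every prime dividing the order of $ME(\bF_Q)$ is at least $N-1$.
\end{lemma}

\begin{proof}
The group $ME(\bF_Q)$ is a quotient of $E(\bF_Q)/E(\bF_q)$. If $\ell$ divides its order, then Frobenius acts with order exactly $N$ on the $\ell$-primary part of $E(\bF_Q)$. This is an abelian $\ell$-group with at most two generators, so $N$ divides $\ell(\ell^2-1)$.
\end{proof}

\begin{definition}
A point $b\in B(\bF_Q)$ is \emph{$(M,\varepsilon)$-good} if
\begin{enumerate}
\item the order of $MA_b$ is prime to $M$;
\item $MA_b$ is a cyclic $R$-module;
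\item $\vartheta(\#MA_b)\leq\varepsilon$.
\end{enumerate}
\end{definition}

If $b$ is good, then $A_b=A_b[M]\oplus MA_b$, and the projection onto $MA_b$ is multiplication by an integer. So for $P\in A_b$ we have $MA_b\subset RP$ if and only if the projection of $P$ generates $MA_b$. At most two primes of $R$ lie over each $\ell$, and therefore
\begin{equation}\label{e-gen}
\#\{\text{non-generators of }MA_b\}\leq2\varepsilon\cdot\#MA_b.
\end{equation}

We say that a statement holds for \emph{sufficiently divisible} $M$ if it holds for $M=(\Lambda!)^a$ whenever $\Lambda$ is large and $a$ is large in terms of $\Lambda$.

\begin{proposition}\label{p-good}
Let $\varepsilon>0$ and let $M$ be sufficiently divisible.
\begin{enumerate}
\item For large $N$, at most $\varepsilon Q$ points of $B(\bF_Q)$ are not $(M,\varepsilon)$-good.
\item For fixed $n$ prime to $M$, at most $(2\vartheta(n)+o(1))Q$ points $b\in B(\bF_Q)$ satisfy $\gcd(\#A_b,n)>1$.
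\end{enumerate}
If $\cE$ is isotrivial, then for every $\varepsilon'>0$ and large $N$ all points are $(M,\varepsilon')$-good.
\end{proposition}

\begin{proof}
\setcounter{cas}{0}
We treat the two kinds of families separately.

\begin{cas}
Suppose that $\cE$ is isotrivial.
\end{cas}

The curve $\cE_b$ becomes isomorphic to $E_0$ over $\bF_{Q^{12}}$, so $A_b$ embeds in $E_0(\bF_{Q^{12}})$. Let $M$ be divisible by $p$, by the conductor of $R$ and by $\#E_0(\bF_{q^{12}})$. By Lemma \ref{l-constant}, every prime dividing $\#MA_b$ is at least $N-1$. For large $N$ the order of $MA_b$ is thus prime to $Mn$, which also gives (2). Moreover
\[
\vartheta(\#MA_b)\leq\frac{\log(4q^N)}{(N-1)\log(N-1)}=o(1).
\]
For $\ell\nmid M$ the ring $R\otimes\bZ_\ell$ is a product of discrete valuation rings, and the Tate module of $\cE_b$ is free of rank one over it. Every finite submodule of $\cE_b[\ell^\infty]$ is therefore cyclic, and so is $MA_b$.

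\begin{cas}
Suppose that $\cE$ is not isotrivial.
\end{cas}

Take $\Lambda\geq p$ large and let $\ell>\Lambda$. By (M2) and (M3), the complement of the zero section in $\cE[\ell]$ is a geometrically connected tame \'etale cover of $B$ of degree $\ell^2-1$. Its genus is $O(\ell^2)$. By the Weil bound it has at most $Q+c\ell^2\sqrt{Q}$ points over $\bF_Q$, where $c$ depends only on $B$. Hence
\begin{align}
\#\{b:\ell\mid\#A_b\}&\leq2Q/\ell+2c\ell\sqrt{Q},\label{e-div}\\
\#\{b:A_b\supset(\bZ/\ell)^2\}&\leq2Q/\ell^2+2c\sqrt{Q}.\label{e-noncyc}
\end{align}
Assertion (2) follows from \eqref{e-div}.

If $A_b\supset(\bZ/\ell)^2$, then $\ell\mid Q-1$ by the Weil pairing, and there are $O(\log Q)$ such primes. By \eqref{e-noncyc}, the $\ell$-primary part of $A_b$ is cyclic for all $\ell>\Lambda$, except for at most $2Q/\Lambda+o(Q)$ points $b$.

For large $Q$, at most seven primes larger than $Q^{1/7}$ divide $\#A_b$. Using \eqref{e-div} for the smaller primes, we get
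\[
\sum_{b\in B(\bF_Q)}\ \sum_{\ell>\Lambda,\ \ell\mid\#A_b}\frac1\ell\leq\frac{2Q}{\Lambda}+o(Q).
\]
So the inner sum exceeds $\varepsilon$ for at most $2Q/(\varepsilon\Lambda)+o(Q)$ points $b$. For large $\Lambda$, the two exceptional sets have at most $\varepsilon Q/2+o(Q)$ elements in total.

Now let $\ell\leq\Lambda$, where $\ell=p$ is allowed. Consider the closure in $\cE$ of the points of exact order $\ell^a$ of the generic fibre. By (M2), the number of its geometric components is at most a constant $c_\ell$ independent of $a$. So it has at most $c_\ell Q+o(Q)$ points over $\bF_Q$. If $A_b$ has an element of order $\ell^a$, then it has at least $\ell^{a-1}$ of them, and they all lie on this curve. This happens for at most $c_\ell\ell^{1-a}Q+o(Q)$ points $b$.

Take $a$ so large that $\sum_{\ell\leq\Lambda}c_\ell\ell^{1-a}\leq\varepsilon/4$. Outside all the exceptional sets, $M=(\Lambda!)^a$ kills the $\ell$-primary part of $A_b$ for each $\ell\leq\Lambda$, and $b$ is good.
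\end{proof}

\subsection{Sections which generate}

The next proposition is the Gupta--Murty argument. We have not tried to optimise the number of sections.

\begin{proposition}\label{p-GM}
Let $P_1,\dots,P_s$ be sections of $\cE\to B$. Suppose that
\begin{enumerate}
\item $\cE=E_0\times B$, $s=1$ and $P_1\colon B\to E_0$ is non-constant; or
\item $\cE$ is not isotrivial, $s=85$ and the $P_i$ are linearly independent over $\bZ$.
\end{enumerate}
Let $0<\varepsilon\leq1/4$, let $M$ be sufficiently divisible and let $N$ be large. Then at least $Q/2$ points $b\in B(\bF_Q)$ are $(M,\varepsilon)$-good and satisfy $MA_b\subset RP_i(b)$ for some $i$.
\end{proposition}

\begin{proof}
In case (1), all points are good. By Proposition \ref{p-good} and \eqref{e-gen}, only $o(Q)$ points $P\in E_0(\bF_Q)$ fail to satisfy $ME_0(\bF_Q)\subset RP$. They have $o(Q)$ preimages under $P_1$.

Consider case (2), and write $M=(\Lambda!)^a$. Say that $P_i$ \emph{fails at $\ell$} over $b$ if $\ell\mid\#A_b$ and $P_i(b)\in\ell A_b$. If $b$ is good and $P_i$ fails at no prime $\ell>\Lambda$, then $MA_b\subset\bZ P_i(b)$.

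\setcounter{step}{0}
\begin{step}
Over all but $85Q/\Lambda+o(Q)$ points $b$, no $P_i$ fails at a prime $\ell$ with $\Lambda<\ell\leq Q^{1/7}$.
\end{step}

By (M1) we may suppose that $P_i\notin\ell\,\cE(k(B))$ for all $\ell>\Lambda$. By Lemma \ref{l-affine}(1), the curve
\[
\{(b,\tau,\xi)\mid\tau\in\cE_b[\ell]\setminus\{0\},\ \xi\in\cE_b,\ \ell\xi=P_i(b)\}
\]
is geometrically connected. It is a tame \'etale cover of $B$ of degree less than $\ell^4$, so it has at most $Q+c\ell^4\sqrt{Q}$ points over $\bF_Q$. Each $b$ over which $P_i$ fails at $\ell$ accounts for at least $\ell(\ell-1)$ of them. The number of exceptional points is therefore at most
\[
85\sum_{\Lambda<\ell\leq Q^{1/7}}\Bigl(\frac{Q}{\ell(\ell-1)}+2c\ell^2\sqrt{Q}\Bigr)\leq\frac{85Q}{\Lambda}+O(Q^{13/14}).
\]

\begin{step}
For all but $o(Q)$ points $b$, any thirteen of the $P_i(b)$ generate a subgroup of index less than $Q^{1/7}$ in $A_b$.
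\end{step}

Otherwise thirteen of them generate a group of order at most $H=4Q^{6/7}$. By the pigeonhole principle, some non-trivial combination $P$ of these thirteen sections, with coefficients of absolute value at most $H^{1/13}$, vanishes at $b$. There are $O(H)$ such combinations. Each is a non-zero section, and its number of zeros is $O(\widehat{h}(P)+1)=O(H^{2/13})$, where $\widehat{h}$ is the N\'eron--Tate height (see \cite[Chapter III]{Sil94}). So there are $O(H^{15/13})=O(Q^{90/91})$ exceptional points.

\begin{step}
We conclude.
\end{step}

For large $\Lambda$ and $N$, at least $Q/2$ points $b$ are good and are not exceptional in Steps 1 and 2. Fix one of them. At most seven primes $\ell>Q^{1/7}$ divide $\#A_b$. For each of these, $\ell A_b$ has index at least $\ell$, so at most twelve sections fail at $\ell$. As $7\cdot12<85$, some $P_i$ fails at no prime $\ell>\Lambda$.
\end{proof}

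\section{Rational curves through given points}\label{s-proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
The last assertion follows from the first and (K3). Let $Y$, $f$ and $g$ be as in Proposition \ref{p-two}. The points $x_j$ lift to smooth fibres of $f$, and a rational curve through the lifts maps to a rational curve through the $x_j$. We may thus suppose that $X=Y$.

We will find points $z_j$ on one rational curve, and move them in three stages
\[
z_j\ \overset{f}{\longmapsto}\ w_j\ \overset{g}{\longmapsto}\ y_j\ \overset{f}{\longmapsto}\ x_j
\]
by Lemma \ref{l-move}.

\setcounter{step}{0}
\begin{step}
We choose the rational curves and the finite field.
\end{step}

Put $s=1$ if $f$ is isotrivial, and $s=85$ otherwise. By Propositions \ref{p-isotrivial} and \ref{p-rank}, there are a smooth connected curve $B$ dominating the base of $f$ and $\bP^1$-morphisms $\zeta_1,\dots,\zeta_s\colon B\to Y$ with the following properties. Each $\zeta_i$ maps into a rational curve, and the sections $P_i=\pi_f\circ\zeta_i$ of $B\times_{\bP^1}J_f$ are linearly independent over $\bZ$. In the isotrivial case we replace $B$ by a cover over which $J_f$ becomes constant. Then $P_1$ is non-constant, since it is not torsion. We shrink $B$ as in \eqref{e-cover}.

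Choose $\bF_q$ over which all these data, the points $x_j$, and the objects of Subsection \ref{ss-mult} for $f$ and $g$ are defined. For $b\in B(\bF_Q)$, let $A_b$ be the group of $\bF_Q$-points of the fibre of $B\times_{\bP^1}J_f$ over $b$.

\begin{step}
We prepare the first move.
\end{step}

Put $\varepsilon=1/(1000r)$, and choose $M_1$ sufficiently divisible for Propositions \ref{p-good} and \ref{p-GM}. By the pigeonhole principle, there are an index $i$ and an infinite set $\mathcal{N}$ of primes such that, for $N\in\mathcal{N}$, at least $Q/170$ points $b\in B(\bF_Q)$ satisfy
\begin{equation}\label{e-first}
b\text{ is }(M_1,\varepsilon)\text{-good}\quad\text{and}\quad M_1A_b\subset R_f\pi_f(\zeta_i(b)).
\end{equation}
Write $\zeta=\zeta_i$, and let $C$ be the rational curve containing its image. Put
\[
W=W_f(\zeta,M_1),\qquad\delta=\frac{1}{400\deg(W/Y)},\qquad\varepsilon'=\frac{\delta}{10r}.
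\]

\begin{step}
We prepare the other two moves.
\end{step}

Let $E_j$ be the Jacobian of the fibre of $f$ through $x_j$. Choose $M_3$ divisible by $d_f$ and by all the numbers $\#E_j(\bF_q)$, and define
\[
\gamma_j\colon E_j\to Y,\qquad\gamma_j(e)=x_j+M_3e.
\]
By transversality, $g\circ\gamma_j$ is non-constant. Let $B_j\subset E_j$ be a dense open subset, defined over $\bF_q$, as in \eqref{e-cover} for $h=g$. For $e\in B_j(\bF_Q)$, let $A'_e$ be the group of $\bF_Q$-points of the fibre of $B_j\times_{\bP^1}J_g$ over $e$.

Choose a multiple $M_2$ of $d_g$ such that Proposition \ref{p-good} holds with $(M_2,\varepsilon')$ for each of the $r$ families $B_j\times_{\bP^1}J_g\to B_j$. Put
\[
W'_j=W_g(\gamma_j,M_2).
\]
It is important that $\delta$ was fixed before $M_2$.

\begin{step}
For each $j$ we find $Q=q^{N_j}$ and points $(b,v)\in W(\bF_Q)$ and $(e,u)\in W'_j(\bF_Q)$ with the same image $w_j\in Y$, such that
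\begin{enumerate}
\item[(a)] $b$ satisfies \eqref{e-first};
\item[(b)] $e$ is $(M_2,\varepsilon')$-good and $M_2A'_e\subset R_g\pi_g(w_j)$;
\item[(c)] the orders
\[
n_j=\#M_1A_b,\qquad n'_j=\#M_2A'_e,\qquad n''_j=\#M_3E_j(\bF_Q)
\]
are prime to $M_1n_1\cdots n_{j-1}$, to $M_2n'_1\cdots n'_{j-1}$ and to $M_3n''_1\cdots n''_{j-1}$ respectively.
\end{enumerate}
\end{step}

We argue by induction on $j$, and let $N$ tend to infinity in $\mathcal{N}$. The condition on $n''_j$ holds for large $N$ by Lemma \ref{l-constant}. By induction, $\vartheta(n_1\cdots n_{j-1})\leq r\varepsilon$ and $\vartheta(n'_1\cdots n'_{j-1})\leq r\varepsilon'$.

By Proposition \ref{p-good}(2), the number of points $b$ which satisfy (a) and the condition on $n_j$ is at least
\[
\Bigl(\frac1{170}-2r\varepsilon-o(1)\Bigr)Q\geq\frac{Q}{300}.
\]
By Corollary \ref{c-count}, for large $N$ at least $Q^2/400$ points of $(W\times_YW'_j)(\bF_Q)$ lie over such $b$. Their images form a subset
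\[
\Omega\subset W'_j(\bF_Q),\qquad\#\Omega\geq\delta Q^2.
\]

We now count the points $(e,u)\in W'_j(\bF_Q)$ which violate (b) or the condition on $n'_j$. At most $\varepsilon'Q$ points $e$ are not good. At most $(2r\varepsilon'+o(1))Q$ good points $e$ violate the condition on $n'_j$. For good $e$, the image $w=\gamma_j(e)+M_2u$ satisfies
\[
\pi_g(w)=\pi_g(\gamma_j(e))+d_gM_2u.
\]
Since $d_g\mid M_2$, the map $u\mapsto d_gM_2u$ is a surjective homomorphism $A'_e\to M_2A'_e$. So, as $u$ varies, the projection of $\pi_g(w)$ is uniformly distributed in $M_2A'_e$. By \eqref{e-gen}, condition (b) fails for a proportion at most $2\varepsilon'$ of the points $u$. Altogether we discard at most
\[
(3\varepsilon'+2r\varepsilon'+o(1))Q^2\leq(\delta/2+o(1))Q^2
\]
points. For large $N$ some point of $\Omega$ remains, and it gives the required data.

\begin{step}
We conclude.
\end{step}

With the data of Step 4 for the index $j$, put $z_j=\zeta(b)$ and $y_j=\gamma_j(e)$. Then
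\[
w_j=z_j+M_1v,\qquad y_j=w_j-M_2u,\qquad x_j=y_j-M_3e.
\]
The first and third equalities take place in smooth fibres of $f$, and the second in a smooth fibre of $g$.

The points $z_j$ lie on $C$. By (a) we have $M_1v\in R_f\pi_f(z_j)$. Moreover $n_j$ kills $M_1v$, and $M_1n_j$ kills $\pi_f(z_j)\in A_b$. By (c) and Lemma \ref{l-move}, the points $w_1,\dots,w_r$ lie on a rational curve.

By (b) we have $-M_2u\in R_g\pi_g(w_j)$. Lemma \ref{l-move}, applied to $g$ and the integers $M_2,n'_1,\dots,n'_r$, shows that $y_1,\dots,y_r$ lie on a rational curve.

Finally, $\pi_f(y_j)=\pi_f(x_j)+d_fM_3e$, and $M_3$ kills $\pi_f(x_j)\in E_j(\bF_q)$. Hence
\[
M_3\pi_f(y_j)=d_fM_3\cdot M_3e.
\]
The order of $M_3e$ divides $n''_j$, which is prime to $d_fM_3$. Thus $-M_3e\in\bZ\pi_f(y_j)$. Lemma \ref{l-move}, applied to $f$ and the integers $M_3,n''_1,\dots,n''_r$, shows that $x_1,\dots,x_r$ lie on a rational curve.
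\end{proof}

\begin{corollary}\label{c-rank5}
Let $X$ be a K3 surface with $\rho(X)\geq5$ or an Enriques surface over $k$. Then every closed point of $X$ lies on a rational curve, and there is a dense open subset $U\subset X$ such that every finite subset of $U(k)$ lies on a rational curve.
\end{corollary}

\begin{proof}
A K3 surface of Picard rank at least $5$ has an elliptic fibration \cite[Chapter 11]{Huy16}, so Theorem \ref{t-main} applies. As $p$ is odd, an Enriques surface has an \'etale double cover by a K3 surface of Picard rank at least $10$. Both assertions descend along this cover.
\end{proof}

We end with a consequence for singular Calabi--Yau surfaces.

\begin{corollary}
Let $S$ be a projective klt surface over $k$ with $K_S\equiv0$, whose minimal resolution is neither abelian nor bielliptic. Suppose that $S$ has a nef Cartier divisor $L\not\equiv0$ with $L^2=0$. Then there is a dense open subset $U\subset S$ such that every finite subset of $U(k)$ lies on a rational curve.
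\end{corollary}

\begin{proof}
If $S$ has a singularity which is not canonical, then $S$ is rational by \cite[Lemma 2.15]{BS23}, and the assertion follows by interpolation in $\mathbb{A}^2$. Otherwise the minimal resolution is an Enriques surface or a K3 surface. In the first case we apply Corollary \ref{c-rank5}. In the second, the pull-back of $L$ defines an elliptic fibration by (K2), and we apply Theorem \ref{t-main}.
\end{proof}

\end{document}
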